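\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Or}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ax}{ax}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\title{Collisions and global rigidity of hyperbolic cone-$3$-manifolds beyond the angle $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract}

\noindent Hyperbolic cone-$3$-manifolds are locally determined by their cone angles when these are smaller than $2\pi$. Global rigidity has been known in general only up to $\pi$, because beyond this value the singular locus can collide with itself. We show how to continue a deformation through such collisions. We deduce global rigidity for singular links with cone angles in $[\pi,4\pi/3)$, in every closed orientable manifold without non-separating spheres. For a knot in such a manifold, every cone angle smaller than $4\pi/3$ therefore determines the metric. The range from $4\pi/3$ to $2\pi$ remains open.

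\medskip
\noindent{\bf R\'esum\'e}

\noindent Nous montrons comment prolonger une d\'eformation de c\^ones-vari\'et\'es hyperboliques \`a travers les collisions du lieu singulier. Nous en d\'eduisons la rigidit\'e globale pour les entrelacs d'angles coniques dans $[\pi,4\pi/3)$, dans toute vari\'et\'e ferm\'ee orientable sans sph\`ere non s\'eparante.

\section{Introduction}

In their 1998 article \cite{HK}, Hodgson and Kerckhoff showed that a closed hyperbolic cone-$3$-manifold, singular along a link and with cone angles at most $2\pi$, can only be deformed by changing its angles. Montcouquiol \cite{Mo} and Weiss \cite{W2} extended this to singular graphs with angles smaller than $2\pi$; see also \cite{MM}. The global question is the analogue for cone-manifolds of Mostow's theorem and of the Stoker problem: do the topological type and the cone angles determine the metric? The answer is negative if angles larger than $2\pi$ are allowed \cite{Iz}. For smaller angles the question is raised in \cite{Mo}, and the answer is expected to be positive \cite{MWYY}. To our knowledge, it has been established for arbitrary links only in the following range.

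\begin{Thm}[Kojima, \cite{Ko}]\label{thm:Ko}
Two hyperbolic cone structures on a closed orientable $3$-manifold, with the same singular link and the same cone angles, all at most $\pi$, are isometric.
\end{Thm}

Weiss \cite{W1} proved the same for graphs. In both proofs the angles are decreased until Mostow rigidity applies. This method breaks down beyond $\pi$: as Yoshida showed \cite{Yo}, two strands of the singular locus may then run into each other while the angles decrease. The goal of this article is to get past this obstacle.

\begin{Thm}\label{thm:main}
Let $L$ be a link in a closed orientable $3$-manifold $X$, such that no embedded sphere meets $L$ transversally in exactly five points. Then two hyperbolic cone structures on $X$ with singular locus $L$ and the same cone angles, all in $[\pi,4\pi/3)$, are isometric.
\end{Thm}

The assumption on spheres holds as soon as every sphere in $X$ separates, for instance if $X$ is irreducible. Together with Theorem \ref{thm:Ko} we obtain:

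\begin{Cor}
A closed, orientable, irreducible hyperbolic cone-$3$-manifold whose singular locus is a knot with cone angle smaller than $4\pi/3$ is determined by its topological type and its cone angle.
\end{Cor}

When two strands meet, we let them stay hooked to each other like two ropes. They form a vertex of valency four, and a curve in the link of this vertex records how they are tangled. We call the result a \emph{clasped manifold}. It is \emph{taut} if the strands actually press against each other, which is expressed by a CAT(1) condition (Section \ref{sec:def}). Let $\Or$ be the orbifold with underlying space $X$ and singular locus $L$ of order $2$. Theorem \ref{thm:main} is a consequence of the following.

\begin{Thm}\label{thm:path}
Let $(X,L)$ be as in Theorem \ref{thm:main}, with $\Or$ hyperbolic. Every taut clasped manifold with angles in $(\pi,4\pi/3)$ is joined to $\Or$ by a continuous path of taut clasped manifolds, along which the angles decrease linearly to $\pi$. Two taut clasped manifolds with the same angles are isometric.
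\end{Thm}

These results fall short of the full conjecture. The value $4\pi/3$ is the angle beyond which three strands can meet at a point, and we do not know how to deform through such collisions. We also do not treat singular graphs, nor links having some angles smaller than $\pi$ and others larger.

\medskip

The article is organized as follows. Section 2 introduces clasped manifolds and determines when a vertex is about to open. Our use of CAT(1) branched covers of the links is inspired by Panov and Petrunin \cite{PP}. In Section 3 we show that taut manifolds are locally parametrized by their angles, even across a collision. This relies on the coordinates of \cite{Mo} and on an inequality of Hodgson--Kerckhoff type; other splittings of vertices are studied in \cite{MW}. In Section 4 we prove a compactness theorem. Its main ingredient is a Margulis lemma, obtained from Stern's level set formula \cite{St} applied to a Green function, as in \cite{MuW,AMO}. Section 5 concludes along the lines of Kojima's argument.

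\section{Clasped manifolds}

\subsection{Definitions}\label{sec:def}

We assume $X$ connected, denote by $L_e$, $e\in E$, the components of $L$, and set
$$\Theta=(\pi,4\pi/3)^E\cup\{(\pi,\dots,\pi)\}.$$
Until Section 5 we assume that $(X,L)$ satisfies the hypotheses of Theorem \ref{thm:path}, so that $\Or=\Hy^3/G$. A subgroup of $G$ is \emph{elementary} if it is finite or virtually cyclic. We use two standard properties.

\begin{itemize}
\item[(G1)] Finite subgroups of $G$ have order at most $2$, since $L$ is a link. An infinite elementary subgroup lies in a unique maximal one, which is its own normalizer. An elementary subgroup containing two distinct involutions is infinite dihedral.
\item[(G2)] Every action of $G$ on an $\R$-tree with elementary arc stabilizers has a global fixed point \cite{MS}.
\end{itemize}

A \emph{clasped manifold} with angles $\theta\in\Theta$ is a hyperbolic cone-manifold $Y$ with the following data. Each singular edge or circle has a label $e\in E$ and cone angle $\theta_e$. The link $S_v$ of each vertex $v$ has four cone points, and carries an isotopy class of simple closed curves $\nu_v$ separating them into two pairs. Replace a neighborhood of each $v$ by the trivial two-string tangle in which $\nu_v$ bounds a disc separating the strings. We require the result to be homeomorphic to $(X,L)$, compatibly with the labels. We also require the infinite dihedral orbifold group of each tangle to inject into $G$; by (G1), this means that its two generating involutions remain distinct. Isometries of clasped manifolds must preserve labels and curves.

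The link $S=S_v$ has cone angles $\alpha,\alpha,\beta,\beta$, and by the Gauss--Bonnet formula
\begin{equation}\label{eq:area}
\area(S)=2\alpha+2\beta-4\pi<\min(\alpha,\beta).
\end{equation}
In particular there are no vertices when all angles equal $\pi$.

Give order $2$ to the cone points of $S$, and let $P$ be the universal cover of this orbifold. It is a plane with cone angles $2\alpha$ and $2\beta$, and its deck group is $\mathbb Z^2\rtimes\{\pm1\}$. Each cone point $y\in P$ is fixed by a deck involution $\sigma_y$, and $\nu=\nu_v$ lifts to a primitive translation, still denoted by $\nu$. We say that $(S,\nu)$ is \emph{taut} if the cylinder $P/\nu$ is CAT(1), and that $Y$ is taut if all its links are.

Collapse to a point each component of the preimage of each tangle in $\Hy^3$, and lift the metric of $Y$. We obtain a complete, simply connected space $\hat Y$ with $\hat Y/G=Y$. Its edges have angles $2\theta_e\geq2\pi$, and the links of its vertices are the cylinders $P/\nu$. So if $Y$ is taut, $\hat Y$ is CAT($-1$) \cite{BH}. Every element of $G$ then has a fixed point or an axis \cite{Br}. The fixed set of an involution is a convex line, hence a geodesic, which we call a \emph{string}. Meanwhile $Y$ itself is an Alexandrov space of curvature at least $-1$.

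\subsection{Local models}\label{sec:models}

Fix $\alpha,\beta>\pi$ and a geodesic $Z\subset\Hy^3$ oriented from south to north. Consider the slab between two planes orthogonal to $Z$ at distance $s\geq0$. In each plane draw a line meeting $Z$, so that the two lines make an angle $\varphi$ after parallel transport. Glue the faces of a wedge of angle $\alpha-\pi$ to the two halves of the northern plane, and similarly a wedge of angle $\beta-\pi$ to the southern plane. The result $N(\varphi,s)$ has two singular lines, with angles $\alpha$ and $\beta$. We call $s$ the \emph{gap}, and the midpoint of $Z$ in the slab the \emph{center}. For $s>0$, the universal cover $\hat N(\varphi,s)$ of the associated orbifold of order $2$ is a chain of slabs joined by pairs of wedges, and it is CAT($-1$).

For $s=0$ and $0<\varphi<\pi$, $N(\varphi,0)$ is the cone over a link $S(0,\varphi)$, which we deform as follows. Take the suspension of a circle of length $2\pi+2u$, with $u$ small. Remove a geodesic bigon around the north pole, symmetric under the rotation by $\pi+u$ and with angles $2\pi-\alpha$. Remove a similar bigon around the south pole, with angles $2\pi-\beta$, whose vertices are shifted in longitude by $\varphi$. The two bigons are disjoint. Gluing together the two sides of each, we obtain a link $S(u,\varphi)$ with two \emph{seams}, and $\nu$ is the curve separating the seams. The length $l$ of the northern seam satisfies
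\begin{equation}\label{eq:seam}
\cos(l/2)=-\sin(u/2)/\sin(\alpha/2),
\end{equation}
and likewise in the south. So $l-\pi$ has the sign of $u$. We say that $(S,\nu)$, or the corresponding vertex, is \emph{straight} if it is isometric to some $S(0,\varphi)$.

A sequence of clasped manifolds $Y_k$ \emph{converges} to a cone-manifold $Y$ if the following holds for some $r>0$.
\begin{itemize}
\item For each vertex $v$ of $Y$, there is a ball of radius $r$ in $Y_k$ which is either a cone over a link $S_{k,v}$, or the ball about the center of $N(\varphi_k,s_k)$ with $s_k\to0$. In the second case put $S_{k,v}=S(0,\varphi_k)$. The links $S_{k,v}$ converge to $S_v$.
\item Outside the concentric balls of radius $r/2$, $Y_k$ converges to $Y$, compatibly with the labels and with these identifications.
\end{itemize}
Here convergence is by diffeomorphisms preserving the singular loci, with bi-Lipschitz constants tending to $1$. The curves of $Y_k$ or of the models give curves $\nu_{k,v}$ in $S_v$. If $Y$ is clasped and $\nu_{k,v}=\nu_v$, we say that $Y_k\to Y$ \emph{as clasped manifolds}. Continuity of families refers to this notion.

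\subsection{Taut links}

A spherical metric with at least three cone angles, all smaller than $2\pi$, is unique in its conformal class \cite{LT}. So the conformal involution of $S$ which exchanges the two ends of each strand is an isometry. It lifts to an isometry $\tau$ of $P$ with $\tau^2=\nu$ and $\sigma_y\tau\sigma_y=\tau^{-1}$. We set
$$m(\nu)=\min_{x\in P}d(x,\tau x).$$

\begin{Lem}\label{lem:link}
Let $\alpha,\beta\in(\pi,4\pi/3)$.
\begin{enumerate}
\item If $P$ is CAT(1), it has no closed geodesic of length $2\pi$, and it remains CAT(1) under small deformations of $S$.
\item If $P$ is CAT(1), then $(S,\nu)$ is taut if and only if $m(\nu)\geq\pi$. If $m(\nu)=\pi$, it is straight.
\item Near a straight link, $S(u,\varphi)$ is taut if and only if $u\geq0$.
\end{enumerate}
\end{Lem}

\begin{proof}
A cocompact, locally CAT(1) surface is CAT(1) if and only if it has no closed geodesic shorter than $2\pi$ \cite[II.4]{BH}. In a CAT(1) space, two geodesics of length $\pi$ with the same endpoints, making an angle smaller than $\pi$ at one end, span a spherical lune \cite{BB}.

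We first note that $P$ contains no open hemisphere free of cone points. Otherwise some ball $B(x,\pi/2)\subset S$ would contain no cone point. Since $S$ has curvature at least $1$ and diameter less than $\pi$, the complement of this ball is convex. The ball is then a smooth disc with concave boundary, so its area is at least $2\pi$, contradicting \eqref{eq:area}.

1. A closed geodesic of length $2\pi$ in $P$ is an isometrically embedded circle. Suppose there is one, and choose it to bound a disc $\Delta$ of least area. Assume that a translate $g\Delta\neq\Delta$ overlaps $\Delta$. The discs are not nested, since they have the same area, so $\partial\Delta\cap g\partial\Delta$ is disconnected. By uniqueness of geodesics shorter than $\pi$, it consists of two antipodal points. Hence $g\partial\Delta$ cuts $\Delta$ into two bigons with sides of length $\pi$. By minimality neither is bounded by a closed geodesic, so both are lunes. Then $\Delta$ is a lune of angle at least $\pi$ without interior cone points, which we have excluded.

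So the interior of $\Delta$, divided by its stabilizer, embeds in $S$. If the stabilizer is trivial, the Gauss--Bonnet formula gives $\area(S)\geq\area(\Delta)\geq2\pi$. Otherwise $\Delta$ contains a cone point, say of angle $2\alpha$, and $\area(S)\geq\frac12\area(\Delta)\geq\alpha$. Both contradict \eqref{eq:area}. The second assertion follows, because closed geodesics shorter than $2\pi$ for nearby metrics would subconverge to a closed geodesic of length at most $2\pi$.

2. A loop winding several times around the cylinder $P/\tau$ splits at its self-intersections into essential loops. So the shortest essential loop of $P/\nu$ has length $2m(\nu)$, which gives the first assertion.

Let $c$ be a $\tau$-invariant line realizing $m(\nu)$. It passes through a cone point $y$, since otherwise parallel curves would be shorter. The involution $\tau\sigma_y$ exchanges $y$ and $\tau y$, and it preserves the segment $[y,\tau y]\subset c$ exactly when $\sigma_y$ preserves $c$. If $y'$ is a cone point inside this segment, $\sigma_y$ and $\sigma_{y'}$ cannot both preserve $c$: their product would be a translation shifting $c$ by less than the primitive translation $\nu$ does.

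Now let $m(\nu)=\pi$. By the above we can choose $y$ so that $[y,\tau y]$ is either smooth and invariant under $\tau\sigma_y$, or different from its image. In the second case the segment and its image span a lune by part 1, and we replace the segment by the middle meridian of this lune. In both cases we get a shortest essential loop in $P/\nu$ which is invariant under $\sigma_y$ and smooth away from $y$ and $\tau y$. It is disjoint from its other translates, since cutting and pasting at a regular crossing would shorten it. It therefore projects to an embedded smooth arc of length $\pi$ in $S$. This arc joins the two ends of one strand, say those of angle $\beta$, and $\nu$ is the curve surrounding it.

Cut $S$ along this arc and insert a lune of angle $2\pi-\beta$. We obtain a sphere with two cone points, that is, the suspension of a circle of length $\alpha$. The inserted lune lies in the sector of width $\pi$ between the meridians through its vertices. Rotating the lune about its vertices inside this sector does not change the surface obtained by removing it. Once it is centered, this surface is $S(0,\varphi)$.

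3. As $s\to0$, distances in $\hat N(\varphi,s)$ converge to those in the cone over the cylinder of $S(0,\varphi)$. This cone is thus CAT($-1$), so straight links are taut. By part 1, $P$ is CAT(1) for nearby links. If $u<0$, then $m(\nu)<\pi$ by \eqref{eq:seam}. Conversely, if $m(\nu)<\pi$, the segment $[y,\tau y]$ is the unique geodesic between its ends. So its midpoint is the fixed point $p$ of $\tau\sigma_y$, and $d(y,p)<\pi/2$. Half of a seam lifts to a local geodesic from $y$ to $p$, which is minimizing because it is shorter than $\pi$. By \eqref{eq:seam}, $u<0$.
\end{proof}

\section{Local deformations}

In this section $Y$ is a taut clasped manifold with angles $\theta^0$. We denote by $\Sigma$ its singular locus, by $M$ its regular part, by $V$ its set of vertices, and by $W\subset V$ the straight ones. Let $\E$ be the flat bundle of local Killing fields on $M$.

\subsection{Holonomy coordinates}

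\begin{Thm}[\cite{Mo}, see also \cite{HK,W2}]\label{thm:Mo}
For each $v\in V$ there are holomorphic functions $f^v_1,f^v_2$ which, with the traces of the four meridians, are local coordinates on the $SL(2,\C)$-character variety of the link, and in which the unitary characters are the real points. The character variety of $M$ is smooth at the holonomy of $Y$, with tangent space $H^1(M;\E)$. The complex traces of the meridians of the edges and circles of $\Sigma$, together with the functions $\Im f^v_i$, form a local real chart.
\end{Thm}

Let $\mathcal R$ be the set of nearby characters for which all meridians with label $e$ are rotations by one real angle $\theta_e$. It is an analytic manifold of dimension $|E|+2|V|$.

At a straight vertex we use other coordinates. The holonomy of $S(u,\varphi)$ is analytic in the parameters, so it extends to complex $(u,\varphi)$. Varying $\varphi$ moves the northern half relative to the southern half by a screw motion along $Z$. We write $s=\pm\Im\varphi$ for the northward translation length of this motion. For $u=0$ and $s>0$ we obtain the holonomy of $N(\Re\varphi,s)$ minus a ball.

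Let $\lambda$ be the longitude, counterclockwise about $Z$. Let $\chi$ be a function equal to $0$ south of a thin annulus around $\nu$, and to $1$ north of it. The unit translation $T_Z$ and the unit rotation $R_Z$ are parallel sections of $\E$ over this annulus. The tangent vectors $\partial_s$ and $\partial_\varphi$ are represented by $d\chi\otimes T_Z$ and $\pm d\chi\otimes R_Z$, while $\partial_u$ restricts on the annulus to the class of $\pi^{-1}d\lambda\otimes R_Z$. Orienting the link as the boundary of a ball, we have
\begin{equation}\label{eq:cup}
\int d\chi\wedge d\lambda=-2\pi.
\end{equation}
So $\partial_u$ and $\partial_\varphi$ have nonzero cup product, and are independent. Therefore $(u,\varphi)$ are holomorphic coordinates on the surface of characters with given meridian traces, and the unitary ones correspond to real $(u,\varphi)$.

\subsection{An infinitesimal inequality}

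\begin{Prop}\label{prop:ineq}
Consider a nonzero tangent vector to $\mathcal R$ at the holonomy of $Y$. Assume that $\dot\theta=0$, that $\Im\dot f^v_i=0$ for $v\notin W$, and that $\dot u_v$ is real for $v\in W$. Then
$$\sum_{v\in W}\dot u_v\dot s_v>0.$$
\end{Prop}

\begin{proof}
As in \cite{HK}, identify $\E$ with $TM\otimes\C$. A Killing field $K$ with $\nabla_wK=r\times w$ corresponds to $K+ir$, and the flat connection is $D_w\xi=\nabla_w\xi+i\,\xi\times w$. An $\E$-valued $1$-form is a complex endomorphism $b=b_1+ib_2$, and it is closed if and only if
\begin{equation}\label{eq:closed}
d^\nabla b(w,w')=i(\tr b-b^T)(w\times w').
\end{equation}
For closed $b$, the real $2$-form $\omega=\langle b_1\wedge b_2\rangle$ then satisfies
$$d\omega=q(b)\,d\!\vol,\qquad q(b)=\sum_{j=1,2}\big(\tr b_j^2-(\tr b_j)^2\big).$$
Note that $q(b)=|b|^2$ if $b$ is symmetric and traceless.

Since $\dot\theta=0$, our class vanishes on every meridian. We can thus represent it by a closed form $b$ of the following kind, as in \cite{Mo}. Near a vertex, $b$ is pulled back from the link and vanishes near the cone points. Along an edge or circle, it is a multiple of $dz$, where $z$ is the arclength, with values in the span of the translation and the rotation along it. This form is in $L^2$, and $\omega$ vanishes near the edges.

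Near a vertex $v$, $\E$ splits into translations through $v$ and rotations fixing $v$. We may take the translation part of $b$ to be $0$ if $v\notin W$, and $\dot s_v\,d\chi\otimes T_Z$ if $v\in W$. As the radius of a sphere around $v$ tends to zero, the integral of $\omega$ over it tends to the cup product of the translation and rotation parts. By \eqref{eq:cup} this is $-2\dot u_v\dot s_v$ for $v\in W$, and otherwise it is $0$. Stokes' formula gives
\begin{equation}\label{eq:Q}
\int_Mq(b)=2\sum_{v\in W}\dot u_v\dot s_v.
\end{equation}
The left side does not change if we add $D\xi$ to $b$, for $\xi$ of compact support in $M$, and hence for $\xi$ in the closure $H^1_0$ of such sections. So it suffices to find $\xi\in H^1_0$ such that $b+D\xi$ is symmetric and traceless: \eqref{eq:Q} is then $\|b+D\xi\|^2$, which is positive because $b$ is not exact.

Consider the Dirac operator $\D(\xi,f)=(\curl\xi+\nabla f,-\dv\xi)$ on compactly supported sections. By the Bochner formula, its closure has domain $H^1_0$. We claim that this closure is self-adjoint (compare \cite{Ch}). Let $w\in L^2$ satisfy $\D w=\pm2iw$; we must show that $w$ lies in the domain, for then $w=0$.

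Near an edge, cut $w$ off and mollify it along the edge. Mollification commutes with $\D$, and reduces the question to the transverse operator. Up to bounded terms, this is a sum of Cauchy--Riemann operators on functions and $1$-forms of a two-dimensional cone. If $\zeta$ is a holomorphic coordinate at the apex, neither $\zeta^{-1}$ nor $\zeta^{-1}d\zeta$ is square integrable, because the angle is less than $2\pi$. So these operators have a single closed extension, and $w$ is locally in $H^1_0$ away from the vertices.

Near a vertex, the refined Kato inequality gives $|\nabla|w||^2\leq(\frac23+\delta)|\nabla w|^2+C_\delta|w|^2$. Hence $\Delta|w|^{3/5}\geq-C|w|^{3/5}$, where $\Delta=\dv\nabla$. The mean value inequality gives $|w|=O(r^{-3/2})$, so $|w|^{3/5}=o(r^{-1})$, and $w$ is bounded by the maximum principle. Cutting off near the vertices now proves the claim.

Put $\ax b=\sum_je_j\times be_j$, where $(e_j)$ is an orthonormal frame. It vanishes exactly when $b$ is symmetric. We have $\ax D\xi=\curl\xi+2i\xi$ and $\tr D\xi=\dv\xi$, and the trace of \eqref{eq:closed} reads $\dv\ax b=2i\tr b$. By the claim we can solve
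$$(\D+2i)(\xi,f)=(-\ax b,\tr b)$$
in $H^1_0$. Taking the divergence of the first equation and using the second, we find $\Delta f=4f$, so $f=0$. The two equations now say that $b+D\xi$ is symmetric and traceless.
\end{proof}

\subsection{Deforming through a collision}

\begin{Prop}\label{prop:local}
There are a neighborhood $U$ of $\theta^0$ in $\Theta$ and a continuous family of taut clasped manifolds $Y(\theta)$, $\theta\in U$, with angles $\theta$ and $Y(\theta^0)=Y$, such that:
\begin{enumerate}
\item if $Y_k$ is taut with angles $\theta_k$, and $Y_k\to Y$ as clasped manifolds, then $Y_k$ is isometric to $Y(\theta_k)$ for large $k$;
\item the volume of $Y(\theta)$ increases along segments on which the angles decrease.
\end{enumerate}
\end{Prop}

\begin{proof}
By Proposition \ref{prop:ineq}, the map
$$\mathcal R\to\R^E\times\R^{2(|V|-|W|)}\times\C^W$$
given by $\theta$, the $\Im f^v_i$ for $v\notin W$, and the $u_v$ for $v\in W$ has injective differential. By the dimension count it is a local chart. Consider the submanifold where these $\Im f^v_i$ and $\Im u_v$ vanish. It has coordinates $(\theta,u)\in\R^E\times\R^W$, and $s=(s_v)$ is an analytic function on it. By Proposition \ref{prop:ineq} again, for some $c>0$,
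\begin{equation}\label{eq:mono}
\langle s(\theta,u)-s(\theta,u'),u-u'\rangle\geq c|u-u'|^2
\end{equation}
near $(\theta^0,0)$. We look for solutions of
\begin{equation}\label{eq:LCP}
u_v\geq0,\qquad s_v\geq0,\qquad u_vs_v=0\qquad(v\in W).
\end{equation}
For two solutions the left side of \eqref{eq:mono} is nonpositive, so there is at most one small solution for each $\theta$. To find one, apply Brouwer's theorem on $K=\{u\geq0,\ |u|\leq r\}$ to the projection of $u-s(\theta,u)$. This gives $u\in K$ with $\langle s(\theta,u),u'-u\rangle\geq0$ for all $u'\in K$. Taking $u'=0$ we get $c|u|\leq|s(\theta,0)|$, so $|u|<r$ for $\theta$ near $\theta^0$, and $u$ solves \eqref{eq:LCP}. By uniqueness it depends continuously on $\theta$.

Now apply the Ehresmann--Thurston deformation theorem to the complement of small balls around the vertices, filling in the edges as in \cite[Section 4]{Mo}. Nearby characters in $\mathcal R$ correspond bijectively to nearby structures on this complement, up to thickening. For our character, the collar of the boundary sphere at $v$ has the holonomy of a collar in one of the following models:
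\begin{itemize}
\item the cone over a link close to $S_v$, if $v\notin W$;
\item the cone over $S(u_v,\varphi_v)$, if $v\in W$ and $s_v=0$;
\item $N(\Re\varphi_v,s_v)$, if $v\in W$ and $s_v>0$.
\end{itemize}
By the uniqueness in the same theorem, we can glue in these models. This defines $Y(\theta)$. It is taut by Lemma \ref{lem:link}, because $m(\nu_v)>\pi$ for $v\notin W$ and $u_v\geq0$ for $v\in W$.

In the situation of part 1, the holonomy of $Y_k$ outside the balls converges to that of $Y$. Where $Y_k$ has a gap, the vertex $v$ is straight, $u_v=0$ and $s_v>0$. Where $Y_k$ has a vertex, the holonomy of its link is unitary. If moreover $v\in W$, this link is $S(u_v,\varphi_v)$, so $s_v=0$, and $u_v\geq0$ by Lemma \ref{lem:link}. Thus \eqref{eq:LCP} holds, and $Y_k$ has the same holonomy and the same model balls as $Y(\theta_k)$. The two are therefore isometric.

Along a segment, the solution of \eqref{eq:LCP} is continuous and semianalytic. Outside a discrete set, $Y(\theta)$ is thus locally a smooth family with fixed singular locus. Part 2 follows from the Schl\"afli formula.
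\end{proof}

\noindent{\bf Remark.} At a vertex $v\notin W$, the curve $\nu_v$ was used only through the inequality $m(\nu_v)>\pi$. On a given link $m$ takes a discrete set of values, and a small deformation multiplies them by factors uniformly close to $1$. So $U$ can be chosen independently of these curves, and in part 1 they may depend on $k$.

\section{Compactness}

In this section $Y$ is a taut clasped manifold with volume at least $v_0>0$ and angles at most $\theta_{\max}<4\pi/3$. All constants depend only on $(X,L)$, $v_0$ and $\theta_{\max}$.

\subsection{Volume bounds}

\begin{Lem}\label{lem:vol}
The volume of $Y$ is at most a constant $V_0$, and some unit ball in $Y$ has volume at least a constant $v_1>0$. If a fixed finite generating set of $G$ moves some point of $\hat Y$ by at most $R$, the diameter of $Y$ is at most $CR$.
\end{Lem}

\begin{proof}
Fix a torsion-free subgroup $\Gamma\subset G$ of finite index and a triangulation of $\Hy^3/\Gamma$. We define a $\Gamma$-equivariant map $\Hy^3\to\hat Y$ as follows. Send the vertices to the orbit of a point and the edges to geodesics. Fill each triangle by a $1$-Lipschitz image of its hyperbolic comparison triangle, using Reshetnyak's majorization theorem. Fill each tetrahedron by the geodesic cone from one vertex over its boundary. This map is equivariantly homotopic to the collapsing map. It therefore has degree one on the quotients and is onto, which gives the diameter bound.

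In a CAT($-1$) space, the Jacobian of the geodesic cone over a surface, at distance $t$ from the surface, is at most $e^{-2t}$. So each tetrahedron has volume at most $2\pi$. The part of a hyperbolic triangle at distance more than $R$ from its incenter has area at most $Ce^{-R}$. Hence, up to a volume $Ce^{-R}$, $Y$ is covered by a fixed number of balls of radius $2R$. For a suitable $R$ one of them has definite volume, and we conclude by the Bishop--Gromov inequality.
\end{proof}

\subsection{A Margulis lemma}

For a closed surface $F\subset Y$ avoiding the vertices and transverse to $\Sigma$, put
$$\chi_\theta(F)=2\pi\chi(F)-\sum_{x\in F\cap\Sigma}(2\pi-\theta_x),$$
where $\theta_x$ is the cone angle at $x$. Let $\kappa=2\pi-\theta_{\max}>2\pi/3$, and fix $c$ with $0<c<\min(\kappa,6\kappa-4\pi)$.

\begin{Lem}\label{lem:side}
If $F$ is connected and $\chi_\theta(F)>-c$, then $F$ separates $Y$. One of its sides $\Omega$ has elementary image in $G$, and $\vol(\Omega)\leq\area(F)$.
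\end{Lem}

\begin{proof}
The surface $F$ is a torus disjoint from $\Sigma$, or a sphere meeting $\Sigma$ in at most five points, hence at most four. So its orbifold group is virtually abelian and has elementary image in $G$. By (G2), the action of $G$ on the tree dual to the preimage of $F$ in $\Hy^3$ has a fixed point. It follows that $F$ separates, and that one side $\Omega$ has the same image in $G$ as $F$.

This image preserves a point or a line in $\hat Y$. The distance $d$ to that set descends to $\Omega$. Since $\hat Y$ is CAT($-1$), we have $(\sinh d)''\geq\sinh d$ along geodesics \cite{AB}. So $\Delta d\geq2\tanh d$ on the regular part, and $\Delta\log\cosh d\geq1$. The function $\log\cosh d$ is $1$-Lipschitz and $\Sigma$ has codimension two, so the divergence theorem gives $\vol(\Omega)\leq\area(F)$.
\end{proof}

\begin{Prop}\label{prop:marg}
There is a constant $\varepsilon>0$ such that, for every $x\in\hat Y$, the elements of $G$ moving $x$ by less than $\varepsilon$ generate an elementary group.
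\end{Prop}

\begin{proof}
Let $\bar x\in Y$ be the image of $x$. By Lemma \ref{lem:vol} and the Bishop--Gromov inequality, there are constants $r_1,v_2>0$ and a closed ball $B=B(p,r_1)$ with $\vol(B)\geq v_2$ and $d(p,\bar x)\geq5r_1$. Let $h$ be the Green function of $Y\setminus B$ with pole $\bar x$, extended by zero on $B$. For a regular value $t>0$, set $F_t=\{h=t\}$ and
$$w=|\nabla h|,\qquad A(t)=\area(F_t),\qquad f(t)=\int_{F_t}w^2.$$
The flux $\int_{F_t}w$ equals $1$.

\emph{Bounds.} We use the standard analysis on Alexandrov spaces \cite{KMS,ZZ}. By Laplacian comparison, $h\geq C^{-1}d(\bar x,\cdot)^{-1}-C$ on $B(\bar x,r_1)$. The function $\min(h,t)$ has energy $t$ and vanishes on $B$. By the Poincar\'e inequality, $\{h>t\}$ meets $B(p,3r_1)$ in a set of volume at most $C/t$. As $h$ is subharmonic on this ball, it is less than a constant $T_0\geq1$ on $B(p,2r_1)$. For $t\geq T_0$, the level $F_t$ is thus at distance at least $(Ct)^{-1}$ from $\bar x$ and from $B$. Yau's gradient estimate gives $w\leq Ct^2$ on $F_t$. Also $\int_t^{2t}A\leq(V_0t)^{1/2}$, by the coarea formula and the Cauchy--Schwarz inequality. Hence
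\begin{equation}\label{eq:bounds}
f(t)\leq Ct^2\quad(t\geq T_0),\qquad\int_{T_0}^\infty A(t)\,\frac{dt}t\leq C.
\end{equation}

\emph{The level set inequality.} Let $K$ be the Gauss curvature of the levels. Stern's formula \cite{St} and the refined Kato inequality give, on regular levels,
$$\Delta w\ \geq\ \frac34\frac{|\nabla w|^2}w-(3+K)w\ \geq\ \frac3h\langle\nabla w,\nabla h\rangle-\frac{3w^3}{h^2}-(3+K)w.$$
We multiply by $\zeta(h)$, where $\zeta(t)=\psi(\log t)/t$ and $\psi\geq0$ has compact support, and integrate by parts. Critical levels are discarded as in \cite{St}. The singular locus gives no boundary term: it has zero capacity, and $w$ is locally bounded, hence locally in $H^1$ by the Bochner formula.

Near an edge of angle $\theta_e$, separation of variables gives $h=h_0(z)+O(r^\gamma)$ with $\gamma=2\pi/\theta_e>1$, and the corresponding bounds on two derivatives. So for almost every $t$, $F_t$ avoids the vertices, meets $\Sigma$ orthogonally, and has integrable curvature with $\int_{F_t}K=\chi_\theta(F_t)$. We obtain
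$$\int\Big(\zeta''+\frac{3\zeta'}t\Big)f\,dt\geq-\int\zeta\,\big(3A+\chi_\theta(F_t)\big)\,dt.$$
Now $\zeta''+3\zeta'/t=(\psi''-\psi)/t^3$. If $\psi$ is supported in $(\log T_0,\infty)$, \eqref{eq:bounds} therefore gives
\begin{equation}\label{eq:level}
\int\psi(\log t)\big(3A+\chi_\theta(F_t)\big)\frac{dt}t\geq-C\int|\psi''|.
\end{equation}

\emph{Choice of a level.} By the maximum principle, $\{h>t\}$ and $\{h<t\}$ are connected. So either $F_t$ is connected, or none of its components separates. In the latter case $\chi_\theta(F_t)\leq-c$ by Lemma \ref{lem:side}. In all cases $\chi_\theta(F_t)\leq4\pi$.

Call $t$ good if $\chi_\theta(F_t)>-c$ and $A(t)<v_2$. If there is no good value in $[T_0,T]$, then
$$\chi_\theta(F_t)\leq-c+(4\pi+c)A(t)/v_2$$
on this interval. Take $0\leq\psi\leq1$, supported in $(\log T_0,\log T)$ and equal to $1$ except within distance $1$ of the ends. Then \eqref{eq:bounds} and \eqref{eq:level} give $c\log(T/T_0)\leq C$. So there is a good value $t$ below some constant $T$.

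For this $t$, Lemma \ref{lem:side} provides a side of $F_t$ with elementary image and volume less than $v_2$. It cannot contain $B$, so it is $\{h>t\}$. By the lower bound on $h$, it contains $B(\bar x,\varepsilon)$ for a constant $\varepsilon$. The proposition follows.
\end{proof}

\begin{Cor}\label{cor:diam}
The diameter of $Y$ and the length of $\Sigma$ are bounded by a constant $C_0$. Balls of radius $r\leq1$ in $Y$ have volume at least $C^{-1}r^3$.
\end{Cor}

\begin{proof}
We follow Bestvina \cite{Be} and Paulin \cite{Pa}. Suppose that the minimal displacement of a fixed generating set of $G$ is unbounded along a sequence $\hat Y_k$. After rescaling, an ultralimit is an action on an $\R$-tree without global fixed point. An element fixing an arc of the tree acts, on the middle part of a long segment of $\hat Y_k$, as a translation up to an error tending to zero. So commutators of such elements move the midpoint by amounts tending to zero. By Proposition \ref{prop:marg}, finitely many commutators in an arc stabilizer generate an elementary group. The stabilizer thus contains no nonabelian free group and is elementary, contradicting (G2).

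So the displacement is bounded, and Lemma \ref{lem:vol} bounds the diameter. The length of a component of $L$ is the translation length of its longitude, so it is bounded too. The last assertion follows from the Bishop--Gromov inequality.
\end{proof}

\subsection{Limits}

We now describe $\hat Y$ where two strings come close.

\begin{Lem}\label{lem:two}
Let $\ell\neq\ell'$ be strings at distance at most $\varepsilon/8$, with involutions $\sigma,\sigma'$. Let $H$ be the maximal elementary group containing them, and let $\mathcal U$ be the open $\varepsilon/4$-neighborhood of $\{x:d(x,\sigma\sigma'x)\leq\varepsilon/4\}$.
\begin{enumerate}
\item $\mathcal U$ embeds isometrically and $H$-equivariantly in a model. The model is either the cone over the link of a vertex with stabilizer $H$, or $\hat N(\varphi,s)$ with $0<s\leq d(\ell,\ell')$.
\item The corresponding ball of radius $\varepsilon/8$ in $Y$, about the vertex or the center, is isometric to the ball in the quotient of the model.
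\item The string $\ell'$ cannot stay within $\varepsilon/4$ of a segment of $\ell$ of length $C_0$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Proposition \ref{prop:marg} and (G1), $H$ exists and is infinite dihedral. The set $\mathcal U$ is convex and $H$-invariant, and $\sigma\sigma'$ moves its points by less than $\varepsilon$. So every string meeting $\mathcal U$ belongs to an involution of $H$. Let $\gamma$ generate the cyclic subgroup of index two of $H$.

1. If $\gamma$ has a fixed point, it is a vertex $v$, unique by convexity and hence fixed by $H$. All strings meeting $\mathcal U$ pass through $v$. So each geodesic from $v$ in $\mathcal U$ is regular or follows a string, and polar coordinates embed $\mathcal U$ in the cone.

Otherwise $\gamma$ has an axis $Z\subset\mathcal U$, and $\mathcal U$ contains no vertex. The involutions of $H$ act on $Z$ by reflections. Their strings therefore cross $Z$ orthogonally, at points $z_j$ with constant spacing $s\leq d(\ell,\ell')$. Each of these strings projects to the single point $z_j$ under the nearest point projection to $Z$. So the geodesics normal to $Z$ at other points are regular in $\mathcal U$, and sweep out parts of slabs. Those issuing from $z_j$ sweep out parts of two wedges along the string. These normal coordinates embed $\mathcal U$ in $\hat N(\varphi,s)$.

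2. An element of $G$ that moves the vertex or the center by at most $\varepsilon/4$ generates with $\gamma$ an elementary group. It therefore lies in $H$.

3. A longitude $g$ commutes with $\sigma$ and translates $\ell$ by at most $C_0$. If the assertion failed, $\ell'$ and $g\ell'$ would both pass within $\varepsilon/4$ of a point of $\ell$. Then $g\sigma'g^{-1}\in H$, so $gHg^{-1}=H$ and $g\in H$ by (G1). But an involution of $H$ commutes with no element of infinite order of $H$.
\end{proof}

\begin{Prop}\label{prop:cpt}
Let $Y_k$ be taut clasped manifolds with volumes at least $v_0$ and angles $\theta_k\to\theta\in\Theta$. Then a subsequence converges to a cone-manifold $Y$. For large $k$, the curves $\nu_{k,v}$ make $Y$ a taut clasped manifold. Its straight vertices, and the curves at these vertices, do not depend on $k$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:two}, the vertices of $Y_k$ and the centers of gaps $s\leq\varepsilon/16$ are uniformly separated, so their number is bounded. Pass to a subsequence along which each gap converges. We call \emph{collision points} the vertices and the centers of the gaps tending to zero.

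The models at collision points do not degenerate. Suppose indeed that two cone points of a link approach each other, or that $\varphi_k$ tends to $0$ or $\pi$ at a gap. Then two distinct strings of the model are at distance $o(1)$ along a segment of length $C_0$ starting at the vertex or at $Z$. The corresponding points of $\hat Y_k$ have the same distance as long as they stay in $\mathcal U$, and this keeps them in $\mathcal U$. This contradicts part 3 of Lemma \ref{lem:two}. Moreover, by Corollary \ref{cor:diam} the areas of the links $S_{k,v}$ are bounded below. So these links subconverge, and there are no collision points if $\theta=(\pi,\dots,\pi)$.

Fix $\eta>0$. We claim that there is $\delta>0$ such that, for large $k$, a ball $B(x,\delta)\subset\hat Y_k$ meets at most one string whenever $x$ projects at distance at least $\eta$ from the collision points. Otherwise two strings at distance $o(1)$ from $x$ would define a collision point by Lemma \ref{lem:two}. By nondegeneracy these strings are a definite distance apart at distance $\eta/2$ from that point, and by convexity they remain so farther away. This proves the claim.

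Such a ball has volume at most $C\delta^3$. If an element of infinite order moved $x$ by $\delta'\leq\delta$, the ball of radius $\delta/2$ in $Y_k$ would have volume at most $C\delta^2\delta'$. By Corollary \ref{cor:diam}, $\delta'$ is bounded below. So away from the collision points, $Y_k$ is covered by balls of definite radius that are either hyperbolic or standard neighborhoods of a single edge. Together with the diameter bound, this gives by the usual compactness argument a subsequence converging to a cone-manifold $Y$ in the sense of Section \ref{sec:models}.

Resolving the vertices of $Y$ along the curves $\nu_{k,v}$ gives the same pair as $Y_k$, and the dihedral groups inject by construction. For each link, $P$ is CAT(1) as a limit of CAT(1) planes. After a further extraction, either $\nu_{k,v}$ is constant and $m(\nu_{k,v})\geq\pi$ by continuity, or $m(\nu_{k,v})\to\infty$. We conclude by Lemma \ref{lem:link}.
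\end{proof}

\section{Global rigidity}

\begin{proof}[Proof of Theorem \ref{thm:path}]
Let $Y_0$ be taut with angles $\theta\in(\pi,4\pi/3)^E$, and put $\theta_t=(1-t)\theta+t(\pi,\dots,\pi)$. Consider the set of $T\in[0,1]$ for which there is a continuous path $(Y_t)_{0\leq t\leq T}$ of taut clasped manifolds with angles $\theta_t$. By Proposition \ref{prop:local} this set is open, and the volume increases along every such path.

Let $t_k$ in this set increase to $T$. The endpoints $Y_{t_k}$ have volume at least $\vol(Y_0)$, so Proposition \ref{prop:cpt} applies. By Proposition \ref{prop:local} and the remark following it, $Y_{t_k}$ belongs for large $k$ to a continuous family of taut manifolds, parametrized by a neighborhood of $\theta_T$ that does not depend on $k$. So the path extends to $T$, and therefore to $t=1$.

The manifold $Y_1$ has all angles equal to $\pi$ and no vertices. It is a hyperbolic orbifold homeomorphic to $\Or$. By Mostow rigidity it is isometric to $\Or$, and the isometry preserves the labels, since these correspond to the conjugacy classes of involutions.

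Now let $Y_0'$ be another taut manifold with angles $\theta$, with path $Y'_t$. The set of $t$ for which $Y_t$ and $Y'_t$ are isometric contains $1$, and it is open by part 1 of Proposition \ref{prop:local}. It is also closed. Indeed, isometries $Y_{t_k}\to Y'_{t_k}$ subconverge to an isometry $Y_t\to Y'_t$ preserving the labels. On a small sphere around a vertex $v$ of $Y_t$, the curve $\nu_v$ is the unique essential curve bounding a disc in the enclosed tangle of $Y_{t_k}$, so the limit preserves the curves as well. Hence $Y_0$ and $Y_0'$ are isometric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since the cone angles are at least $\pi$, either of the two structures makes $\Or$ an orbifold that is locally CAT($-1$). So $\Or$ is developable, with contractible universal cover and word hyperbolic fundamental group \cite[III.$\mathcal G$]{BH}. By the orbifold theorem \cite{BLP}, $\Or$ is hyperbolic.

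If all the angles are larger than $\pi$, the two structures are taut clasped manifolds without vertices, and Theorem \ref{thm:path} applies. Otherwise we use local rigidity \cite{HK} to increase all the angles slightly, by the same amounts in both structures. The deformed structures are isometric, and we let the perturbation tend to zero.
\end{proof}

\end{document}
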